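\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\hi}{hi}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\len}{len}

\title{A note on graphs of large girth and triangles in $C_{2k+1}$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every prime power $q$ we construct arbitrarily large $(q^3+1)$-regular graphs of girth at least $\frac85\log_{q^3}n-2$ and $(q+1)$-regular graphs of girth at least $\frac32\log_q n-1$, where $n$ is the number of vertices. This improves the constant $\frac43$ of Lubotzky, Phillips and Sarnak \cite{LPS} and Margulis \cite{Mar}. It follows that a $C_{2k}$-free graph can have $\Omega(n^{1+4/(5k+4)})$ edges, and a $C_{2k+1}$-free graph as many triangles, which improves the exponent of Lazebnik, Ustimenko and Woldar \cite{LUW} for all large $k$.
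\end{abstract}

\section{Introduction}

Write $ex(n,K_3,C_{2k+1})$ for the largest number of triangles in an $n$-vertex graph with no cycle of length $2k+1$. The case $k=2$ goes back to Bollob\'as and Gy\H ori \cite{BG}. Their upper bound was lowered by Alon and Shikhelman \cite{AS} and by Ergemlidze, Gy\H ori, Methuku and Salia \cite{EGMS}, among others, and Cui, Gy\H ori, Zhang and Zhu \cite{CGZZ} recently showed that the answer is $\frac{1}{3\sqrt3}(1+o(1))n^{3/2}$. For general $k$ even the exponent is unknown. Let $ex(n,\mathcal C_{2k+1})$ be the largest number of edges in an $n$-vertex graph with no cycle of length at most $2k+1$. Gy\H ori and Li \cite{GL} proved that
\begin{equation}\label{eq:GL}
\Omega\big(ex(n,\mathcal C_{2k+1})\big)\le ex(n,K_3,C_{2k+1})\le O(n^{1+1/k}).
\end{equation}
The lower bound is obtained, as in \cite{BG}, by doubling one side of a bipartite graph of large girth.

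This leads to the classical problem of finding dense graphs of large girth. We have $ex(n,\mathcal C_{2k+1})\le ex(n,C_{2k})=O(n^{1+1/k})$ by the theorem of Bondy and Simonovits \cite{BS}. Erd\H os conjectured that the exponent is sharp, and generalized polygons confirm this for $k=2,3,5$. For general $k$, the best lower bound we know of for any of the three functions comes from the construction of Lazebnik, Ustimenko and Woldar \cite{LUW}, who showed in 1995 that
\begin{equation}\label{eq:LUW}
ex(n,\mathcal C_{2k+1})=\Omega\big(n^{1+2/(3k-3+\epsilon)}\big),
\end{equation}
where $\epsilon=0$ for odd $k$ and $\epsilon=1$ for even $k$.

The same barrier appears when the degree $d\ge3$ is fixed. A $d$-regular graph on $n$ vertices has girth at most $(2+o(1))\log_{d-1}n$. Weiss \cite{We} (for $d=3$), Lubotzky, Phillips and Sarnak \cite{LPS}, Margulis \cite{Mar} and Morgenstern \cite{Mor} established that, when $d-1$ is a prime power, there are infinite families with
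\begin{equation}\label{eq:LPS}
\text{girth}\ \ge \left(\tfrac43-o(1)\right)\log_{d-1}n .
\end{equation}

\vspace{3mm}

Both \eqref{eq:LUW} and \eqref{eq:LPS} are improved by the following construction.

\begin{thm}\label{thm:main}
Let $q$ be a prime power.
\begin{enumerate}
\item[(i)] For every $s\ge2$ there is a $(q^3+1)$-regular bipartite graph of girth at least $2s$ with at most $8(q^2+1)\,q^{4s-3-\lceil s/4\rceil}$ vertices.
\item[(ii)] For every $s\ge1$ there is a $(q+1)$-regular bipartite graph of girth at least $4s+2$ with at most $2(q^2+q+1)\,q^{3s-2-\lceil s/3\rceil}$ vertices.
\end{enumerate}
\end{thm}

The graphs in (i) have $n\le 10q^{15s/4-1}$ vertices, so their girth is at least $\frac85\log_{d-1}n-2$. The graphs in (ii) have $n\le 4q^{8s/3}$ vertices, so their girth is at least $\frac32\log_{d-1}n-1$. This includes cubic graphs. A regular bipartite graph has regular spanning subgraphs of all smaller degrees, so (i) also gives the constant $\frac85-o_d(1)$ for every degree $d$. For $s=1$, part (ii) gives the incidence graph of a projective plane.

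\begin{thm}\label{thm:turan}
Let $k\ge2$ and
\[
\alpha_k=\frac{3}{4k+2-\lfloor k/4\rfloor}>\frac{4}{5k+4}.
\]
Then $ex(n,\mathcal C_{2k+1})$, $ex(n,C_{2k})$ and $ex(n,K_3,C_{2k+1})$ are all $\Omega(n^{1+\alpha_k})$. If $k$ is even, the same holds with $\alpha_k$ replaced by $1/(3k/2-\lceil k/6\rceil)$.
\end{thm}

The exponent exceeds the one in \eqref{eq:LUW} for $k=8$ and for every $k\ge10$. We obtain no improvement for the remaining values of $k$, and the conjecture of Erd\H os remains open.

\vspace{3mm}

As in \cite{LPS,Mar,Mor}, our graphs are quotients of a tree by a congruence subgroup. Those papers use quaternion algebras, and the constant $\frac43$ arises because an element $\gamma\equiv1\pmod f$ of norm one has trace congruent to $2$ modulo $f^2$. We use unitary groups of division algebras of degree $N=3$ and $N=4$. Here the reduced norm of $\gamma-1$ is divisible by $f^N$, and it cannot vanish unless $\gamma=1$. This leads to the constant $2N/(N+1)$. The method stops at $N=4$, because unitary groups in five or more variables over a non-archimedean local field have rank at least two.

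The trees are those of Bruhat and Tits (see \cite{Ti}). Unitary groups of division algebras of degree three were used in \cite{Ba} to construct Ramanujan bigraphs, and the algebras below are those of Cartwright and Steger \cite{CS}. We need no results from these papers. We work in a ring of skew polynomials, where the girth estimate is a comparison of degrees, and we rely on two standard facts.

\begin{lem}[Ore \cite{Ore}]\label{lem:ore}
Let $R$ be the ring of Laurent polynomials $\sum a_i\tau^i$ with $a_i\in\F_{q^N}$ and $\tau a=a^q\tau$. Every right ideal of $R$ is principal. If the highest and lowest exponents in $x\neq0$ differ by $w$, then $\dim_{\F_q}R/xR=Nw$.
\end{lem}

\begin{lem}[see {\cite[Chapter V]{Se}}]\label{lem:norm}
Let $O$ be a complete discrete valuation ring which contains $\F_q$ and has a finite residue field. Then the norm map $(\F_{q^N}\otimes_{\F_q}O)^\times\to O^\times$ is onto.
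\end{lem}

\section{Proof of Theorem \ref{thm:main}}

We prove the two parts together. For (i) put $N=4$, $d=q^3+1$ and $g=2s$. For (ii) put $N=3$, $d=q+1$ and $g=4s+2$. In both cases $g\ge4$.

\paragraph{The ring.}
Let $F=\F_{q^N}$ and let $R$ be as in Lemma \ref{lem:ore}. The element $t=\tau^N$ is central, and $R$ is a free module of rank $N^2$ over $Z=\F_q[t,t^{-1}]$. For $x\ne0$, let $\lo(x)$ and $\hi(x)$ be the lowest and highest exponents of $\tau$ in $x$, and call $w(x)=\hi(x)-\lo(x)$ the \emph{width} of $x$. We set $\lo(0)=\infty$. These functions are additive on products, so $R$ has no zero divisors. The units of $R$ are its elements of width $0$. The rule $(a\tau^i)^*=\tau^{-i}a$ defines an involution with $(xy)^*=y^*x^*$ and $\lo(x^*)=-\hi(x)$.

Let $z$ be a commuting variable with $z^N=t$. Send $a\tau^\ell$ to the matrix, indexed by $\mathbb Z/N\mathbb Z$, that has entries $a^{q^i}z^\ell$ in the positions $(i,i+\ell)$ and zeros elsewhere. This extends to a ring homomorphism on $R$. Let $\nr(x)$ be the determinant of the image of $x$. The entry $(i,j)$ involves only exponents congruent to $j-i$ modulo $N$, and raising all coefficients to the power $q$ shifts the rows and columns cyclically. Hence $\nr(x)\in Z$. The following properties can be read off from the matrix.
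\begin{itemize}
\item We have $\nr(xy)=\nr(x)\nr(y)$ and $\nr(x^*)=\nr(x)^*$. The lowest and highest powers of $t$ in $\nr(x)$ are $t^{\lo(x)}$ and $t^{\hi(x)}$.
\item On $F[t]$, the map $\nr$ is the usual norm to $\F_q[t]$.
\item If $x,y\in F[\tau]$ and $\lo(x-y)\ge s$, then $\nr(x)\equiv\nr(y)\pmod{t^{\lceil s/N\rceil}}$.
\end{itemize}
For $N=4$ and $a\in F^\times$, expanding the determinant gives
\begin{equation}\label{eq:nr}
\nr(a\tau-\tau^{-1}a)=-y^{1+q}\left(t+t^{-1}-y^{1-q}-y^{q-1}\right),\qquad\text{where } y=a^{1+q^2}.
\end{equation}

Next we choose an irreducible polynomial $p\in\F_q[t]$ of degree $e=N-2$ and elements $h_0\in R$ and $\iota\in Z$. If $N=3$, let
\[
p=t-1,\qquad h_0=1,\qquad \iota=1.
\]
If $N=4$, the map $a\mapsto a^{(1+q^2)(1-q)}$ takes $F^\times$ onto the subgroup of order $q+1$ of $\F_{q^2}^\times$. Choose $a_0$ whose image $\omega$ is not in $\F_q$, so that $\omega^q=\omega^{-1}\neq\omega$. Let
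\[
p=(t-\omega)(t-\omega^{-1}),\qquad h_0=a_0\tau-\tau^{-1}a_0,\qquad \iota=t-t^{-1}.
\]
In both cases $(\iota h_0)^*=\iota h_0$ and $w(h_0)=e(N-3)$, and $p$ does not divide $\iota$.

Let $S=R[1/p]$. Since $p^*=\pm t^{-e}p$, the involution extends to $S$. The maps $\lo$, $\hi$, $w$ and $\nr$ extend as well, with the same rules for products and for the involution. Elements of $S$ may have negative width, but elements of $R$ may not. The units of $Z[1/p]$ have the form $ct^ip^j$ with $c\in\F_q^\times$, and so
\begin{equation}\label{eq:const}
\nr(x)\in\F_q^\times\quad\text{whenever } x\in S^\times \text{ and } \lo(x)=\hi(x)=0.
\end{equation}
Also $h_0\in S^\times$. Indeed, for $N=4$ and $\beta=a_0^{1-q}$ we have $\tau h_0=a_0^q(\tau^2-\beta)$ and $(\tau^2-\beta)(\tau^2+\beta^{q^2})=t-\omega$, which divides $p$.

\paragraph{The Hermitian space.}
Let $O$ be the completion of $Z$ at $p$ and let $K$ be its field of fractions. The map $t\mapsto t^{-1}$ extends to an involution $u\mapsto\bar u$ of $K$. The residue field of $O$ is $\F_{q^e}$, and the involution acts nontrivially on it when $N=4$. When $N=3$ it acts trivially on the residue field. In that case its fixed field is $\F_q((p^2/t))$, so all fixed elements have even valuation.

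Let $W=F\otimes_{\F_q}O$ and $V=F\otimes_{\F_q}K$. Let $\varphi$ act on the first factor by $a\mapsto a^q$, let the bar act on the second factor, and write $\Tr$ and $\Nm$ for the trace and norm from $V$ to $K$. There is a unit $\zeta\in W$ with
\[
\Nm(\zeta)=t,\qquad \zeta\bar\zeta=1.
\]
If $N=3$ and $q$ is even, take the cube root of $t$ in $1+pO$. Otherwise $1+t$ is a unit of $O$, so $1+t=\Nm(\eta)$ for some $\eta\in W^\times$ by Lemma \ref{lem:norm}, and we take $\zeta=\eta/\bar\eta$.

Let $a\in F$ act on $W$ by multiplication, and let $\tau$ act by $v\mapsto\zeta\varphi(v)$. Then $\tau^N$ acts as the scalar $t$. So $R$ acts $O$-linearly on $W$, and $S$ acts $K$-linearly on $V$. The Hermitian form $(v,v')=\Tr(\bar vv')$ is unimodular on $W$. Every $a\in F$ is self-adjoint for it and $\tau$ is an isometry, so $(xv,v')=(v,x^*v')$ for all $x\in S$. We equip $V$ with the nondegenerate Hermitian form
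\[
\langle v,v'\rangle=\iota\cdot(v,h_0v').
\]
A \emph{lattice} is a free $O$-submodule of $V$ of rank $N$. The dual of a lattice $L$ is $L^\#=\{v:\langle v,L\rangle\subseteq O\}$. We write $\len$ for the length of an $O$-module.

\begin{claim}\label{cl:lattice}
\begin{enumerate}
\item[(a)] If $x\in S$ and $xW\subseteq W$, then $x\in R$.
\item[(b)] Every lattice is of the form $xW$ with $x\in S^\times$.
\item[(c)] If $x\in R\cap S^\times$, then $w(x)=e\cdot\len(W/xW)$.
\end{enumerate}
\end{claim}

\begin{proof}
The maps $1,\varphi,\dots,\varphi^{N-1}$ form an $F$-basis of $\End_{\F_q}(F)$, and hence a $W$-basis of $\End_O(W)$. Each $\tau^i$ acts as a unit of $W$ times $\varphi^i$. Therefore the map
\begin{equation}\label{eq:iso}
R/p^jR\longrightarrow\End_O(W/p^jW)
\end{equation}
is onto for every $j$. Both sides have $q^{ejN^2}$ elements, so it is an isomorphism. Its injectivity gives (a).

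For (b), we may multiply the lattice $L$ by a power of $p$ and assume that $p^jW\subseteq L\subseteq W$. By Lemma \ref{lem:ore}, the right ideal $\{y\in R:yW\subseteq L\}$ equals $xR$ for some $x$. It contains $p^j$, so $x\in S^\times$. Since \eqref{eq:iso} is onto, some $y\in R$ satisfies $yW+p^jW=L$. Both $y$ and $p^j$ lie in $xR$, so $L=xW$.

For (c), choose $j$ with $p^j\in xR$. Then \eqref{eq:iso} gives $R/xR\cong(W/xW)^N$, and we compare dimensions over $\F_q$ using Lemma \ref{lem:ore}.
\end{proof}

Call a lattice $L$ a \emph{point} if $L\subseteq L^\#$ and $\len(L^\#/L)=N-3$. Call a lattice $M$ a \emph{line} if $pM^\#\subseteq M\subseteq M^\#$ and $\len(M^\#/M)=N-1$. Let $T$ be the bipartite graph in which a point $L$ is joined to a line $M$ when $M\subseteq L$. In that case $M\subseteq L\subseteq L^\#\subseteq M^\#$, and so $\len(L/M)=1$.

Let $x\in S^\times$ and $h=x^*h_0x$. Then $\langle xv,xv'\rangle=\iota\cdot(v,hv')$, so $(xW)^\#=xh^{-1}W$. Claim \ref{cl:lattice} now shows that
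\begin{equation}\label{eq:point}
xW\text{ is a point}\iff x^*h_0x\in R\ \text{ and }\ w(x^*h_0x)=w(h_0).
\end{equation}
In particular, $W$ is a point.

\begin{claim}\label{cl:tree}
The graph $T$ is a $d$-regular forest.
\end{claim}

\begin{proof}
For a point $L$, the space $\overline L=L/pL^\#$ has dimension $3$ over $O/pO$, and $\langle\,,\rangle$ induces a nondegenerate form on it. For a line $M$, the space $\overline M=M^\#/M$ has dimension $N-1$, and $p\langle\,,\rangle$ induces a nondegenerate form on it.

The neighbours of a line $M$ are the lattices $M+Ov$ with $v\in M^\#\setminus M$ and $\langle v,v\rangle\in O$. Thus they correspond to the isotropic one-dimensional subspaces of $\overline M$.

If $M$ is a neighbour of a point $L$, then $\ell=pM^\#/pL^\#$ is a one-dimensional subspace of $\overline L$, and $M/pL^\#=\ell^\perp$. As $pM^\#\subseteq M$, the subspace $\ell$ is isotropic. Conversely, suppose that $y\in L$ spans an isotropic one-dimensional subspace of $\overline L$. Then $M=\{v\in L:\langle v,y\rangle\in pO\}$ has dual $L^\#+Op^{-1}y$ and is a line. So the neighbours of $L$ correspond to the isotropic one-dimensional subspaces of $\overline L$.

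If $N=4$, both $\overline L$ and $\overline M$ are three-dimensional Hermitian spaces over $\F_{q^2}$, up to a scalar factor in the form. Each has $q^3+1$ isotropic one-dimensional subspaces. If $N=3$, the form on $\overline L$ is symmetric and bilinear over $\F_q$. Its isotropic vectors form a conic when $q$ is odd. When $q$ is even they form a two-dimensional subspace, since a nondegenerate form in odd dimension is not alternating. Either way there are $q+1$ isotropic one-dimensional subspaces. Every vector of the plane $\overline M$ is isotropic, because $\langle v,v\rangle$ has even valuation. Hence $T$ is $d$-regular.

A nondegenerate space of dimension at most $3$ contains no totally isotropic plane. So in each $\overline L$ and each $\overline M$, distinct isotropic one-dimensional subspaces are not orthogonal.

Now let $L_0,M_1,L_1,\dots,M_m,L_m$ be a walk in $T$ that does not backtrack, where $m\ge1$. Take $v_1\in L_0\setminus M_1$ and put $v_i=p^{i-1}v_1$. We show by induction that $v_i\in L_{i-1}\setminus M_i$ and $v_i\notin L_i^\#$ for $1\le i\le m$. Suppose that $v_i\in L_{i-1}\setminus M_i$. Then $v_i$ spans $L_{i-1}/M_i$, which is not orthogonal to $L_i/M_i$ in $\overline{M_i}$. Thus $v_i\in M_i^\#\setminus L_i^\#$. It follows that $v_{i+1}=pv_i$ lies in $L_i$ and spans the subspace of $\overline{L_i}$ corresponding to $M_i$. If $i<m$, this subspace is not orthogonal to the one corresponding to $M_{i+1}$, so $v_{i+1}\notin M_{i+1}$. This completes the induction.

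We have $v_m\in L_0$ and $v_m\notin L_m$, so the walk is not closed.
\end{proof}

\paragraph{The group.}
Let
\[
\Gamma=\{\gamma\in S^\times:\ \gamma^*h_0\gamma=h_0,\ \ \lo(\gamma-1)\ge s\}.
\]
This is a group of isometries of $\langle\,,\rangle$, so it acts on $T$, taking points to points and lines to lines. The defining congruence at the low end forces one at the high end. Indeed, $\gamma^*-1=h_0(\gamma^{-1}-1)h_0^{-1}$ gives $\lo(\gamma^*-1)\ge s$, and hence
\begin{equation}\label{eq:width}
\hi(\gamma-1)\le-s\quad\text{and}\quad w(\gamma-1)\le-2s\qquad\text{for all }\gamma\in\Gamma\setminus\{1\}.
\end{equation}
The next claim is the main step.

\begin{claim}\label{cl:move}
Let $\gamma\in\Gamma\setminus\{1\}$ and let $X$ be a vertex of $T$. Then every walk from $X$ to $\gamma X$ has length at least $g$.
\end{claim}

\begin{proof}
First let $X=L=xW$ be a point, where $x\in S^\times$, and let the walk have length $2m$. Then there is also a walk of length $2m$ from $L$ to $\gamma^{-1}L$. Points $L',L''$ with a common neighbour satisfy $\len(L'/(L'\cap L''))\le1$. Adding these inequalities along the walk gives
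\[
\len\big(L/(L\cap\gamma^{-1}L)\big)\le m.
\]
By Claim \ref{cl:lattice}, we can write $L\cap\gamma^{-1}L=xbW$ with $b\in R\cap S^\times$ and $w(b)\le em$. Put $\gamma_1=x^{-1}\gamma x$ and
\[
r=(\gamma_1-1)b.
\]
Both $b$ and $\gamma_1b$ map $W$ into $W$, so $r\in R$. Since $S$ has no zero divisors, $r\neq0$. Hence \eqref{eq:width} gives
\begin{equation}\label{eq:key}
0\le w(r)=w(\gamma-1)+w(b)\le em-2s.
\end{equation}
For $N=4$ this says that $2m\ge2s=g$.

For $N=3$ it is enough to rule out $w(r)=0$, as then $m\ge2s+1$. Suppose that $w(r)=0$. Then $r$ is a unit of $R$, so $u=br^{-1}$ lies in $R\cap S^\times$ and satisfies $\gamma_1u=u+1$. By \eqref{eq:point}, the element $h=x^*x$ lies in $R$ and has width $0$. As $h^*=h$, we get $h\in F^\times$. The identity $\gamma_1^*h\gamma_1=h$ gives $(u+1)^*h(u+1)=u^*hu$, that is,
\begin{equation}\label{eq:u}
(hu)^*+hu+h=0.
\end{equation}
If $q$ is even, the constant term of \eqref{eq:u} reads $h=0$, which is false. Let $q$ be odd. By \eqref{eq:const} and \eqref{eq:width}, $\nr(\gamma)$ is a constant, and this constant is $1$ because $\lo(\gamma-1)\ge1$. From \eqref{eq:u} we have $u^*=-h\gamma_1uh^{-1}$, and so $\nr(u)^*=-\nr(u)$. Therefore $\nr(u)$ vanishes at $t=-1$. This is impossible, since $\nr(u)$ is a unit of $Z[1/(t-1)]$.

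Finally, let $X=M$ be a line. If $\gamma M=M$, then any neighbour $L$ of $M$ gives a walk $L,M,\gamma L$ of length $2<g$, contrary to the first case. Otherwise, let $L$ be the second vertex of a walk from $M$ to $\gamma M$. Deleting the first vertex and appending $\gamma L$ gives a walk of the same length from $L$ to $\gamma L$, and the first case applies.
\end{proof}

It remains to count orbits. Put $H=4(q^2+1)$ if $N=4$ and $H=q^2+q+1$ if $N=3$.

\begin{claim}\label{cl:count}
The group $\Gamma$ has at most $Hq^{N(s-1)+1-\lceil s/N\rceil}$ orbits on the set of points.
\end{claim}

\begin{proof}
Let $L=xW$ be a point, where $x\in S^\times$. By \eqref{eq:point} we have $w(x)=0$. Multiplying $x$ on the right by a unit of $R$ does not change $L$. Using a power of $\tau$, we can arrange that $\lo(x)=\hi(x)=0$. Then, by \eqref{eq:const}, we can use an element of $F^\times$ to arrange that $\nr(x)=1$ as well. Call such an $x$ \emph{normalized}. As $p$ is invertible modulo $\tau^s$, a normalized $x$ has a residue in the unit group $U$ of $F[\tau]/(\tau^s)$. We define the \emph{label} of $x$ to be the pair
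\[
\big(x^*h_0x,\ \ x\bmod\tau^s\big).
\]
If $x$ and $x'$ have the same label, then $x'x^{-1}\in\Gamma$. So points in different orbits have no label in common. Let $\nu=(q^N-1)/(q-1)$. For each of the $\nu$ elements $a\in F$ of norm $1$, the element $xa$ is a normalized generator of $L$, and these elements are distinct modulo $\tau$. Thus each orbit accounts for at least $\nu$ labels.

We count the possible second coordinates first. Let $j=\lceil s/N\rceil$. The map $\nr$ induces a homomorphism from $U$ to $(\F_q[t]/(t^j))^\times$, which is onto by Lemma \ref{lem:norm} applied to $\F_q[[t]]$. The residue of a normalized element lies in the kernel, which has size
\[
\frac{(q^N-1)q^{N(s-1)}}{(q-1)q^{j-1}}=\nu\, q^{N(s-1)+1-j}.
\]

It now suffices to show that $h=x^*h_0x$ takes at most $H$ values. We know that $h\in R$, that $\lo(h)=\lo(h_0)$ and $\hi(h)=\hi(h_0)$, and that $\nr(h)=\nr(h_0)$. If $N=3$, this says that $h$ is an element of $F$ of norm $1$, and there are $q^2+q+1$ of these.

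If $N=4$, then $h^*=-h$, so $h=a\tau+b-\tau^{-1}a$ with $a\in F^\times$, $b\in F$ and $2b=0$. We check that $b=0$ also when $q$ is even. In that case $\pi=p/t=t+t^{-1}+c$, where $c=\omega+\omega^{-1}\ne0$. If $f\in R$ and $f^*=f$, then the coefficients of $t$ and $t^{-1}$ in $f$ agree, so the constant term of $\pi f$ is $c$ times that of $f$. Choose $i$ with $x_1=\pi^ix\in R$. Then $\pi^{2i}h=f_1-f_1^*$ for $f_1=x_1^*a_0\tau x_1\in R$, so $\pi^{2i}h$ has constant term $0$. Hence $c^{2i}b=0$, and $b=0$.

Now \eqref{eq:nr} and $\nr(h)=\nr(h_0)$ show that $y=a^{1+q^2}$ has a prescribed value of $y^{1+q}$, and that $y^{1-q}\in\{\omega,\omega^{-1}\}$. So $y^2$ takes at most two values and $y$ takes at most four. Each value of $y$ comes from $q^2+1$ values of $a$, which gives at most $4(q^2+1)$ values of $h$.
\end{proof}

Theorem \ref{thm:main} follows from the last three claims. Let $G$ be the quotient of $T$ by $\Gamma$. By Claim \ref{cl:move} and $g\ge4$, the action is free, and the neighbours of any vertex lie in distinct orbits. So, by Claim \ref{cl:tree}, $G$ is a simple $d$-regular bipartite graph. A cycle in $G$ lifts to a non-backtracking walk in $T$ from some vertex $X$ to $\gamma X$, where $\gamma\in\Gamma$. Since $T$ is a forest, $\gamma\ne1$, and Claim \ref{cl:move} shows that the cycle has length at least $g$. The two sides of $G$ have the same size, so by Claim \ref{cl:count} it has at most $2Hq^{N(s-1)+1-\lceil s/N\rceil}$ vertices. For $N=4$ and $N=3$ these are the bounds in (i) and (ii). \qed

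\section{Proof of Theorem \ref{thm:turan}}

Let $E=4k+2-\lfloor k/4\rfloor$ and let $n$ be large. By Bertrand's postulate there is a prime $q$ with $\frac12(n/10)^{1/E}\le q\le(n/10)^{1/E}$. Theorem \ref{thm:main}(i) with $s=k+1$ gives a $(q^3+1)$-regular bipartite graph of girth at least $2k+2$ on at most $10q^E\le n$ vertices. Disjoint copies of it cover at least half of a set of $n$ vertices. This yields a bipartite graph $G_0$ of girth at least $2k+2$ with at least $nq^3/4=\Omega(n^{1+\alpha_k})$ edges, and proves the bounds on $ex(n,\mathcal C_{2k+1})$ and $ex(n,C_{2k})$. For even $k$, the same argument applied to Theorem \ref{thm:main}(ii) with $s=k/2$ gives the second exponent.

For triangles we use the doubling construction of \cite{BG,GL}. Replace each vertex on one side of $G_0$ by two adjacent twins. The new graph has at most $2n$ vertices, and it has a triangle for every edge of $G_0$. A cycle of length at most $2k+1$ in it projects onto a subtree of $G_0$. In a doubled tree, every cycle lies in the graph formed by one pair of twins and their common neighbours, and so has length at most $4$. Hence the new graph is $C_{2k+1}$-free, and the bound on $ex(n,K_3,C_{2k+1})$ follows. \qed

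\end{document}
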